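# The Reliability Function of Boolean Multiple-Access Channels with Feedback

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fixed-length coding over a multiple-access channel with noiseless feedback is studied. In each slot, a Boolean function of the inputs of $K$ users is observed through a symmetric binary-input channel. The goal is to find the best exponential decay of the error probability at given rates. A deterministic policy is constructed and shown to be optimal at all positive rates for every two-user channel of this form, and for the noisy modulo-two adder, OR and majority channels with any number of users. The optimal exponent equals that of a single encoder that knows all the messages. A necessary and sufficient condition on the Boolean function is given for this equality. When the condition fails, the exponent is still determined at high rates and in the zero-rate limit.

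***Index Terms*—** Multiple-access channel, feedback, reliability function, sphere-packing bound, straight-line bound.

## I. Introduction

We study how reliably $K$ users can deliver independent messages over a shared channel in $n$ slots. In each slot the channel computes one bit from the $K$ inputs and outputs a noisy version of it. The receiver and all the users see this output. The objective is to choose encoders that minimize the probability that any message is decoded wrongly at time $n$.

The model includes the noisy modulo-two adder and the noisy OR channel, in which the receiver senses whether anyone is transmitting. It can also be read as a search with noisy answers, where each slot poses a yes/no question about the vector of messages. A single encoder may pose any question. Separate encoders may not, because each knows only one coordinate of that vector. Time sharing shows that this restriction costs no capacity. We ask what it costs in reliability.

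### A. Main Results

We attach to the Boolean function a number $\sigma\in[1/K,1]$. It measures how well one slot can check a guess of all the messages when an unknown subset of them is wrong.

If $\sigma\ge 1/2$, the reliability function depends only on the sum rate. It is the sphere-packing curve, continued at low rates by its tangent through Berlekamp's zero-rate exponent. The condition holds for all two-user channels in the class, and for parity and all symmetric threshold functions of any number of inputs.

If $\sigma<1/2$, separate encoding is strictly worse than joint encoding at low rates. We then find the exact zero-rate limit and the exact exponent above an explicit sum rate. For the positive rates below it we obtain only bounds.

The main difficulty is that the users cannot, in general, separate the most likely message vector from all the others. Exponentially many competitors share coordinates with it. We handle this with a potential function that penalizes changes in the weight of every such group of competitors.

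### B. Related Work

For one user, Dobrushin [1] proved the sphere-packing bound for symmetric channels with feedback. Berlekamp [2] found the zero-rate exponent of the binary symmetric channel (BSC). The straight-line argument of Shannon, Gallager and Berlekamp [3] joins the two bounds. Zigangirov [4] attained them at zero rate and above a certain rate by balancing tilted posterior probabilities. His scheme was extended and improved in [5]–[7]. These schemes leave a gap at low positive rates, so we prove all the single-user facts about the reliability function with feedback that we need. Our subject is the case $K\ge2$.

For several users, work on feedback has mostly concerned capacity [8], [9]. Bounds on the variable-length exponent, in the spirit of Burnashev [10], appear in [11]. Without feedback, random coding exponents are given in [12], and Haim, Kochman and Erez [13] showed that linear codes carry the best known single-user exponents over to modulo-additive channels. Their work is the closest in aim to ours. It relies on splitting a linear code among the users, which is not available for the nonlinear feedback schemes above.

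Our policy keeps Zigangirov's idea of splitting a tilted posterior. Regularized maxima and their stability inequality are standard in online convex optimization [14], as is capping the weights [15]. The interpolation between questions in Lemma 2 resembles an argument of Nowak [16]. The converse follows the two-stage plan of [3], and Lemma 5 extends Berlekamp's three-message bound.

## II. Problem Formulation

Logarithms are natural, and $[K]=\{1,\dots,K\}$. User $j$ has a finite input alphabet $\mathcal X_j$. Let $\phi:\prod_j\mathcal X_j\to\{0,1\}$ depend on each of its arguments. On input $x$, the output has law $W_{\phi(x)}$, where $W_0\ne W_1$ are strictly positive distributions on a finite set. We assume that some involution of the output alphabet exchanges $W_0$ and $W_1$. Put
$$\Lambda=\max_y\,\bigl|\ln\bigl(W_1(y)/W_0(y)\bigr)\bigr|.$$

Fix rates $\mathbf R=(R_1,\dots,R_K)$ with all $R_j>0$, and let $R=\sum_jR_j$. User $j$ has $M_j=\lceil e^{nR_j}\rceil$ messages. The message vector $m$ is uniform on $\mathcal M=\prod_j[M_j]$, which has size $N$. The input of user $j$ in slot $t$ is a function of $m_j$ and the past outputs $y^{t-1}$. Given $y^{t-1}$, the encoders therefore define a *question*
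$$b_t(m)=\phi\bigl(f_1(m_1),\dots,f_K(m_K)\bigr).$$

Let $\ell_t(m)=\sum_{u\le t}\ln W_{b_u(m)}(y_u)$. A decoder $\hat m(y^n)$ has error probability
$$P_e=\frac1N\sum_{y^n}\ \sum_{m\ne\hat m(y^n)}e^{\ell_n(m)}.\tag{1}$$
Let $P_e^*$ be its minimum over all codes. Write $E_-(\mathbf R)$ and $E_+(\mathbf R)$ for the lower and upper limits of $-\frac1n\ln P_e^*$. When they agree, their value is the *reliability function* $E(\mathbf R)$.

Define
$$\mu(a)=-\ln\sum_yW_0(y)^aW_1(y)^{1-a},$$
$$E_0(\rho)=-\ln\sum_y\Bigl(\tfrac12W_0(y)^{\frac1{1+\rho}}+\tfrac12W_1(y)^{\frac1{1+\rho}}\Bigr)^{1+\rho}.$$
The function $\mu$ is strictly concave on $[0,1]$ and symmetric about $1/2$. Gallager's function $E_0$ is concave and increases from $0$ to $\mu(1/2)$ on $[0,\infty)$. Its slope at $0$ is the capacity $C$ of $W$ [17].

For $0<a<1/2$, let $\rho_a$ solve $E_0(\rho_a)=\mu(a)$, and set
$$F_a(R)=\max_{0\le\rho\le\rho_a}\{E_0(\rho)-\rho R\}.\tag{2}$$
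For $R\ge E_0'(\rho_a)$ this is the sphere-packing exponent. For smaller $R$ it is the line $\mu(a)-\rho_aR$.

Given input vectors $x,x'$ and $S\subseteq[K]$, let $x^S$ agree with $x'$ on $S$ and with $x$ elsewhere. Say that $(x,x')$ *detects* $S$ if $\phi(x^S)\ne\phi(x)$. Define
$$\sigma=\min_\nu\ \max_{x,x'}\ \nu\{S:(x,x')\text{ detects }S\},\qquad a^*=\min\Bigl\{\frac13,\frac{\sigma}{1+\sigma}\Bigr\},\tag{3}$$
where $\nu$ ranges over distributions on the nonempty subsets of $[K]$.

For each $j$ there are two input vectors that differ only in coordinate $j$ and have different values of $\phi$. This pair detects every $S$ containing $j$, so $\sigma\ge1/K$. It also shows that $\mathbf 1\{m_j\in B\}$ is a question for every $B\subseteq[M_j]$.

## III. The Deterministic RPS Policy

We call the policy *regularized posterior splitting* (RPS). Its parameters are $a=a^*$, real numbers $s,L>0$, and an integer $k\ge1$. Everything it computes depends only on the past outputs, so all users can compute it. Ties are broken in a fixed way.

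### A. The Weights

For a real vector $\alpha$ on $\mathcal M$, let $\alpha_S$ be its marginal on the coordinates in $S$, and put
$$Q(\alpha)=\sum_{\emptyset\ne S\subseteq[K]}\|\alpha_S\|_2^2.$$
Every distribution $\alpha$ satisfies $0\le Q(\alpha)\le2^K$. With $H$ denoting entropy, define
$$J(\alpha;\ell)=\langle\alpha,\ell\rangle+sH(\alpha)-LQ(\alpha),$$
$$\psi(\ell)=\min_{i\in\mathcal M}\ \max_{\alpha:\ \alpha(i)\le a}J(\alpha;\ell),\tag{4}$$
where the maximum is over distributions on $\mathcal M$. In slot $t$, the policy takes a minimizing $i$ for $\ell=\ell_{t-1}$ and the corresponding maximizer $\alpha$.

With only the first two terms of $J$ and no cap, $\alpha$ would be the tilted posterior, proportional to $e^{\ell/s}$. The cap stops one message vector from taking nearly all the weight. The term $Q$ makes the weight of a group such as $\{m:m_1=v\}$ costly to change. Such a group then behaves like a single message, however large it is.

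### B. The Selection Rule

Write $\alpha_j$ for the marginal of user $j$. The policy applies the first of the following rules whose condition holds.

1. Suppose that some user $j$ has a set $B$ of at most $k$ messages with $\alpha_j(B)\in[a,1-a]$. Ask whether $m_j\in B$.
2. Suppose that some user $j$ has $\max_v\alpha_j(v)<a$. Ask whether $m_j\in B$, for a set $B$ with $|\alpha_j(B)-\frac12|\le\frac1{2k}$.
3. Otherwise every user $j$ has a message $c_j$ with $\alpha_j(c_j)>1-a$. Ask a question $b$ that depends only on the set $\{j:m_j\ne c_j\}$ and satisfies $\alpha\{b=1\}\in[a,1-a]$.

Lemma 2 in Appendix A shows that the questions required by Rules 2 and 3 exist. After slot $n$, the decoder outputs a maximizer of $\ell_n$.

## IV. Performance Analysis

We first bound the error probability of RPS, and then compare it with a bound that holds for every code.

**Theorem 1.** *Fix $\rho\ge0$. With $s=1+\rho$, $k=\lceil n^{1/3}\rceil$ and $L=n^{2/3}$, the RPS policy satisfies*
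$$P_e\le N^\rho\exp\bigl(-n\min\{E_0(\rho),\mu(a^*)\}+O(n^{2/3})\bigr),\tag{5}$$
*where the implied constant depends only on $K$, $\Lambda$ and $\rho$. Hence $E_-(\mathbf R)\ge F_{a^*}(R)$.*

*Proof.* We follow the sum of $e^{\psi(\ell_t)}$ over output sequences. It starts at no more than $N^{1+\rho}$, and at time $n$ it bounds $NP_e$ up to a subexponential factor. Apart from small errors, Rule 2 multiplies a term of this sum by at most $e^{-E_0(\rho)}$, and the other rules multiply it by at most $e^{-\mu(a^*)}$. Appendix A gives the details. ∎

**Theorem 2.** *For all positive rates,*
$$E_+(\mathbf R)\le\min\{F_{1/3}(R),\ \mu(a^*)\}.$$
*The bound $F_{1/3}(R)$ holds even if every user knows all the messages.*

*Proof.* The second bound comes from a small set of message vectors that no question splits well. For the first, atypical noise in an initial part of the block leaves many plausible messages. These are grouped into triples, which no question splits well either. Appendix B gives the details. ∎

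The two theorems give the main result.

**Theorem 3.** *The identity*
$$E(\mathbf R)=F_{1/3}(R_1+\dots+R_K)\tag{6}$$
*holds for all positive rates if and only if $\sigma\ge1/2$. For every $\phi$, it holds when $R\ge E_0'(\rho_{a^*})$, and both $E_-(\mathbf R)$ and $E_+(\mathbf R)$ tend to $\mu(a^*)$ as $R\to0$.*

*Proof.* If $\sigma\ge1/2$, then $a^*=1/3$ and the bounds of Theorems 1 and 2 coincide.

For any $\phi$ and $R\ge E_0'(\rho_{a^*})$, both $F_{a^*}(R)$ and $F_{1/3}(R)$ equal the sphere-packing exponent. Since $F_{a^*}(R)\to\mu(a^*)$ as $R\to0$, the two theorems also give the zero-rate limit.

If $\sigma<1/2$, that limit is smaller than $\mu(1/3)=F_{1/3}(0)$, so (6) fails at small rates. ∎

For $K=1$ we have $\sigma=1$. The right side of (6) is therefore the exponent of a single encoder that knows all the messages.

**Corollary 1.** *Identity (6) holds at all positive rates whenever $K=2$. For every $K\ge2$, it also holds for the following functions of binary inputs:*

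*(a) the modulo-two sum;*

*(b) $\mathbf 1\{\sum_jx_j\ge r\}$ for $1\le r\le K$, which includes OR, AND and majority;*

*(c) $\mathbf 1\{\sum_jx_j=1\}$.*

*Proof.* The case $K=2$ follows from $\sigma\ge1/K$. In the other cases it suffices to give a random pair $(x,x')$ that detects each nonempty $S$ with probability at least $1/2$.

For (a), take $x=0$ and $x'$ uniform.

For (b) with $r\ge K/2$, let $x$ be the indicator of a uniformly random $r$-set and let $x'=0$. The pair detects $S$ when $S$ meets this set, which has probability at least $r/K$. For $r<K/2$, let $x$ be the indicator of a uniformly random $(r-1)$-set and let $x'$ be all ones. The probability is then at least $(K-r+1)/K$.

For (c), let $x$ be the indicator of a uniformly random user $j$ and let $x'$ be all ones. Every nonempty $S\ne\{j\}$ is detected. ∎

The condition can fail. Let $\phi$ be the OR of three ANDs on disjoint triples of inputs. At any $x$, at most three of the nine inputs are pivotal. Taking $\nu$ uniform on singletons gives $\sigma\le1/3$. Taking $x$ to be the indicator of a random one of the three triples, with $x'=0$, gives $\sigma\ge1/3$. The zero-rate exponent of this channel is therefore $\mu(1/4)$.

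## V. Extension to Adversarial Errors

Suppose now that the output is $\phi(x)$ itself, except that an adversary may flip it in at most $\tau n$ slots, where $0<\tau<1/3$. The decoder must always be correct. Berlekamp [2] showed that a single user cannot exceed the rate
$$C_{\rm B}(\tau)=\begin{cases}\ln2+\tau\ln\tau+(1-\tau)\ln(1-\tau),&\tau\le\frac{3-\sqrt5}4,\\[2pt](1-3\tau)\ln\frac{1+\sqrt5}2,&\tau\ge\frac{3-\sqrt5}4.\end{cases}$$
This rate is achievable for one user by [2] and [18].

**Theorem 4.** *If $\sigma\ge1/2$, the zero-error capacity region with feedback is $\{\mathbf R\ge0:\sum_jR_j\le C_{\rm B}(\tau)\}$.*

*Proof.* See Appendix C. ∎

## VI. Comparison with Classical Schemes

### A. Time Sharing

Suppose that each user receives a fixed share of the slots and runs its own feedback code. Some user has at most $n/K$ slots. By Theorem 2 for one user, the exponent is at most $\mu(1/3)/K$. With equal rates and equal shares it is at most $F_{1/3}(R)/K$. In that case RPS gains a factor of at least $K$ on the channels of Corollary 1, at every sum rate below capacity.

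### B. Coding without Feedback

Without feedback, even a single encoder has zero-rate exponent only $\mu(1/2)/2$ [3], and random coding attains the sphere-packing bound only for $R\ge E_0'(1)$ [17]. For the BSC with crossover probability $0.01$, whose capacity is about $0.637$ nats, the approximate values are as follows.

| | Zero-rate exponent | Sphere packing attained for |
|---|---|---|
| One encoder, no feedback | $0.807$ | $R\ge0.388$ |
| RPS, any $K$, $\sigma\ge1/2$ | $1.346$ | $R\ge0.027$ |

RPS optimizes over weights on all $N$ message vectors. We make no claim of computational efficiency.

## VII. Conclusion

The fixed-length reliability function with feedback was determined for all Boolean multiple-access channels with symmetric noise and $\sigma\ge1/2$. This condition was shown to be exactly what is needed for separate encoders to match a joint encoder at all rates. For $\sigma<1/2$, the exponent at sum rates in $(0,E_0'(\rho_{a^*}))$ remains open.

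## Appendix A: Proof of Theorem 1

Throughout, $a=a^*\le1/3$. Fix $\ell$, and let $i$ and $\alpha$ be chosen as in (4). The function $J(\cdot;\ell)$ is strictly concave, so $\alpha$ is the unique maximizer for this $i$. The feasible set contains a strictly positive distribution, and entropy has infinite inward slope at the boundary of the simplex. Hence $\alpha$ is strictly positive.

**Lemma 1.** *If $\alpha(c)>a$ for some $c\in\mathcal M$, then $c\ne i$ and $\alpha(i)=a$.*

*Proof.* The constraint gives $c\ne i$. Suppose $\alpha(i)<a$. Then $\alpha$ is a local maximizer of $J$ on the whole simplex, and so is its unique global maximizer. The constraint at $c$ excludes $\alpha$, so it gives a strictly smaller maximum in (4). This contradicts the choice of $i$. ∎

**Lemma 2.** *The selection rule is well defined.*

*Proof.* Assume that Rule 1 does not apply. Then the largest value of each $\alpha_j$ is either below $a$ or above $1-a$.

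Suppose that it is below $a$ for some $j$. List the messages of user $j$ by decreasing weight. The first partial sum that reaches $a$ is less than $2a\le1-a$, so it has more than $k$ terms. The first $k$ weights thus total less than $a$, and every later weight is less than $a/k$. Some partial sum is therefore within $1/(2k)$ of $1/2$, as Rule 2 requires.

Now suppose that $\alpha_j(c_j)>1-a$ for every $j$, and let $c=(c_1,\dots,c_K)$. We claim that $\alpha(c)\le a$. If not, Lemma 1 gives $i\ne c$ with $\alpha(i)=a$. For a coordinate $j$ with $i_j\ne c_j$, this forces $\alpha_j(c_j)\le1-a$, a contradiction.

Let $S(m)=\{j:m_j\ne c_j\}$. Apply (3) to the law of $S(m)$ under $\alpha$ conditioned on $m\ne c$. This gives a pair $(x,x')$ with
$$\alpha\{m:\phi(x^{S(m)})\ne\phi(x)\}\ge\sigma(1-a)\ge a.$$
For $0\le r\le K$, let $b^{(r)}(m)=\phi(x^{S(m)\cap[r]})$. This is a question: user $j$ sends $x'_j$ if $j\le r$ and $m_j\ne c_j$, and sends $x_j$ otherwise.

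Put $p_r=\alpha\{b^{(r)}\ne\phi(x)\}$. Then $p_0=0$ and $p_K\ge a$. Moreover,
$$|p_r-p_{r-1}|\le\alpha\{m_r\ne c_r\}<a.$$
At the first $r$ with $p_r\ge a$, we have $p_r<2a\le1-a$. That question meets the requirements of Rule 3. ∎

The next lemma bounds the change of $\psi$ in one slot. Put
$$\varepsilon=\frac sk+\frac{\Lambda^2(k+5^K)}{4L}.$$

**Lemma 3.** *Let $b$ be the selected question and $\beta=\alpha\{b=1\}$. Let $w_0,w_1>0$ satisfy $|\ln(w_1/w_0)|\le\Lambda$, and put $h(m)=\ln w_{b(m)}$. Under Rule 2,*
$$\psi(\ell+h)-\psi(\ell)\le s\ln\frac{w_0^{1/s}+w_1^{1/s}}2+\varepsilon.\tag{7}$$
*Under Rules 1 and 3,*
$$\psi(\ell+h)-\psi(\ell)\le(1-\beta)\ln w_0+\beta\ln w_1+\varepsilon.\tag{8}$$

*Proof.* Let $\alpha'$ be a distribution with $\alpha'(i)\le a$, and put $\Delta=\alpha'-\alpha$. With $D$ denoting relative entropy, we have the identity
$$J(\alpha';\ell)=J(\alpha;\ell)+\langle\nabla J(\alpha;\ell),\Delta\rangle-sD(\alpha'\|\alpha)-LQ(\Delta).$$
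The gradient term is nonpositive because $\alpha$ is optimal. Using the same $i$ in the definition of $\psi(\ell+h)$, we obtain
$$\psi(\ell+h)-\psi(\ell)\le\max_{\alpha'}\bigl\{\langle\alpha',h\rangle-sD(\alpha'\|\alpha)-LQ(\Delta)\bigr\}.\tag{9}$$
We may extend this maximum to all distributions $\alpha'$.

Under Rule 2, drop the last term. By the Gibbs variational formula, the remaining maximum is
$$s\ln\bigl((1-\beta)w_0^{1/s}+\beta w_1^{1/s}\bigr).$$
Both $\beta$ and $1-\beta$ are at most $\frac12(1+\frac1k)$, which gives (7).

Under Rules 1 and 3, we claim that
$$\langle\Delta,b\rangle^2\le(k+5^K)\,Q(\Delta).\tag{10}$$
For Rule 1, $\langle\Delta,b\rangle$ is a sum of at most $k$ entries of $\Delta_j$, so (10) follows from the Cauchy–Schwarz inequality.

For Rule 3, $b$ is a $\{0,1\}$-valued function of the indicators $\mathbf 1\{m_j=c_j\}$. Its multilinear expansion is
$$b(m)=\sum_{S\subseteq[K]}\gamma_S\,\mathbf 1\{m_S=c_S\},\qquad|\gamma_S|\le2^{|S|}.$$
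Since $\Delta$ has total mass zero, $\langle\Delta,b\rangle=\sum_{S\ne\emptyset}\gamma_S\Delta_S(c_S)$. As $\sum_S\gamma_S^2\le5^K$, the Cauchy–Schwarz inequality again gives (10).

Now drop the relative entropy in (9), and write
$$\langle\alpha',h\rangle=\langle\alpha,h\rangle+\langle\Delta,b\rangle\ln(w_1/w_0).$$
By (10), the maximum is at most
$$\langle\alpha,h\rangle+\max_{u\ge0}\bigl\{\Lambda\sqrt{k+5^K}\,u-Lu^2\bigr\}\le\langle\alpha,h\rangle+\varepsilon.$$
This is (8). ∎

To prove the theorem, apply Lemma 3 with $w_0=W_0(y)$ and $w_1=W_1(y)$, exponentiate, and sum over $y$. The right side of (7) sums to $e^{-E_0(\rho)+\varepsilon}$. The right side of (8) sums to $e^{-\mu(\beta)+\varepsilon}$, and $\mu(\beta)\ge\mu(a)$ because $\beta\in[a,1-a]$. Since $\psi(0)\le s\ln N$, induction gives
$$\sum_{y^n}e^{\psi(\ell_n)}\le N^s\exp\bigl(-n\min\{E_0(\rho),\mu(a)\}+n\varepsilon\bigr).\tag{11}$$

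For any $i$, let $Z_i=\sum_{m\ne i}e^{\ell_n(m)}$. The distribution with weights $e^{\ell_n(m)}/Z_i$ on $m\ne i$ is feasible in (4). Because $s\ge1$, its value of $J$ is at least $\ln Z_i-2^KL$. The maximum-likelihood decision $\hat m$ minimizes $Z_i$, so
$$\psi(\ell_n)\ge\ln Z_{\hat m}-2^KL.\tag{12}$$

Combining (1), (11) and (12) gives (5), since $n\varepsilon+2^KL=O(n^{2/3})$. Finally, $\ln N=nR+O(1)$. Optimizing over $\rho\le\rho_a$ gives $E_-(\mathbf R)\ge F_a(R)$. ∎

## Appendix B: Proof of Theorem 2

### A. The Zero-Rate Bound

Fix $a\in(0,1/2)$, and put $v=\mu'(a)\in(0,\Lambda]$. We begin with two messages.

**Lemma 4.** *Let $P_1$ and $P_2$ be the output laws of two messages over $r$ slots of any feedback code. For all $u_1,u_2>0$,*
$$\sum_{y^r}\min\{u_1P_1(y^r),u_2P_2(y^r)\}\ge u_1^au_2^{1-a}\exp\Bigl(-r\mu(a)-\Bigl|\ln\frac{u_1}{u_2}-rv\Bigr|-\Lambda\sqrt r\Bigr).$$

*Proof.* Let $G_r(u_1,u_2)$ be the left side when $P_1=W_0^{\otimes r}$ and $P_2=W_1^{\otimes r}$. It is homogeneous of degree one, and $G_r\le G_{r-1}$.

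We show by induction on $r$ that the left side is at least $G_r(u_1,u_2)$ for every code. Apply the inductive hypothesis after the first slot. If the first question separates the two messages, the symmetry of $W$ gives the lower bound
$$\sum_yG_{r-1}\bigl(u_1W_0(y),u_2W_1(y)\bigr)=G_r(u_1,u_2).$$
If it does not, homogeneity gives the lower bound $G_{r-1}(u_1,u_2)\ge G_r(u_1,u_2)$.

Let $Y_1,\dots,Y_r$ be independent with law $e^{\mu(a)}W_0^aW_1^{1-a}$. The variables $\xi_t=\ln(W_0(Y_t)/W_1(Y_t))$ have mean $-v$ and variance at most $\Lambda^2$. The inequality $\min\{A,B\}\ge A^aB^{1-a}e^{-|\ln(A/B)|}$ gives
$$G_r(u_1,u_2)\ge u_1^au_2^{1-a}e^{-r\mu(a)}\ \mathbf E\exp\Bigl(-\Bigl|\ln\frac{u_1}{u_2}+\sum_t\xi_t\Bigr|\Bigr).$$
Jensen's inequality and $\mathbf E|\sum_t\xi_t+rv|\le\Lambda\sqrt r$ complete the proof. ∎

**Lemma 5.** *Let $\alpha$ be a distribution on a set $\mathcal C$ of messages, with all weights at most $a$. Suppose that every question $b$ used by a code satisfies $\min\{\alpha\{b=0\},\alpha\{b=1\}\}\le a$. Let $\ell_t^{(1)}\ge\ell_t^{(2)}$ be the two largest log-likelihoods in $\mathcal C$, starting from $\ell_0=0$. Then, for every $T\ge0$,*
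$$\sum_{y^T}e^{\ell_T^{(2)}}\ge\exp\bigl(-T\mu(a)-\Lambda(\sqrt T+2)\bigr).$$

*Proof.* The case $T=0$ is trivial. Let $g_t=\ell_t^{(1)}-\ell_t^{(2)}$, and let $\theta\le T$ be the first time at which $g_t\ge(T-t)v$. The gap $g_t$ changes by at most $\Lambda$ in one slot, so
$$0\le g_\theta-(T-\theta)v\le\Lambda+v\le2\Lambda.$$

Apply Lemma 4 to the two leading messages at time $\theta$ and the remaining $T-\theta$ slots. Since all weights are at most $a$,
$$a\ell_\theta^{(1)}+(1-a)\ell_\theta^{(2)}\ge\langle\alpha,\ell_\theta\rangle.$$
The continuations of a stopped history $y^\theta$ therefore contribute at least
$$\exp\bigl(\langle\alpha,\ell_\theta\rangle-(T-\theta)\mu(a)-\Lambda(\sqrt T+2)\bigr).\tag{13}$$

Let $\beta_t=\alpha\{b_t=0\}$. Define an auxiliary law $\tilde P$ under which, given the past, $y_t$ has distribution $e^{\mu(\beta_t)}W_0^{\beta_t}W_1^{1-\beta_t}$. By hypothesis $\mu(\beta_t)\le\mu(a)$, so
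$$\tilde P(y^\theta)\le\exp\bigl(\langle\alpha,\ell_\theta\rangle+\theta\mu(a)\bigr).$$
Substitute this in (13) and sum over stopped histories. Their $\tilde P$-probabilities add up to one. ∎

Lemma 5 applies to any three messages, with uniform $\alpha$ and $a=1/3$. We now construct a harder set when $\sigma<1/2$, in which case $a=a^*=\sigma/(1+\sigma)$.

Choose two messages $c_j,c_j'$ for each user, and let $\mathcal C$ consist of the $2^K$ resulting vectors. Let $\nu$ attain the minimum in (3). Give weight $a$ to $c$. For each nonempty $S$, give weight $(1-a)\nu(S)$ to the vector that differs from $c$ exactly on $S$.

Each nonempty $S$ is detected by some pair, so $\nu(S)\le\sigma$. All weights are thus at most $(1-a)\sigma=a$. On $\mathcal C$, every question has the form $S\mapsto\phi(x^S)$. The vectors that it separates from $c$ therefore have total weight at most $(1-a)\sigma=a$. The hypotheses of Lemma 5 hold.

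The set $\mathcal M$ contains $\prod_j\lfloor M_j/2\rfloor\ge3^{-K}N$ disjoint sets of this form. Each contributes at least its second largest likelihood to the inner sum in (1). Hence
$$P_e\ge3^{-K}\exp\bigl(-n\mu(a^*)-\Lambda(\sqrt n+2)\bigr).$$
This proves $E_+(\mathbf R)\le\mu(a^*)$ for $\sigma<1/2$. For $\sigma\ge1/2$, it follows from the next subsection, since $F_{1/3}(R)\le\mu(1/3)$.

### B. The Bound at Positive Rates

Here the questions may be arbitrary functions on $\mathcal M$. Fix $\rho\ge0$, put $s=1+\rho$, and define
$$A(y)=\tfrac12W_0(y)^{1/s}+\tfrac12W_1(y)^{1/s},\qquad q(y)=e^{E_0(\rho)}A(y)^s,$$
$$\imath(b,y)=\ln\frac{W_b(y)^{1/s}}{A(y)},\qquad V_b(y)=q(y)e^{\imath(b,y)}\qquad(b=0,1).$$
The measures $V_0$ and $V_1$ have equal mass by symmetry, and their average is the distribution $q$. So both are distributions. Also,
$$W_b(y)=q(y)\,e^{s\,\imath(b,y)-E_0(\rho)}.\tag{14}$$
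By symmetry, the law of $\imath(b,Y)$ under $V_b$ does not depend on $b$. Its mean $I(\rho)$ is continuous in $\rho$, and $I(0)=C$.

**Lemma 6.** *If $0<\lambda\le1$ and $\lambda I(\rho)<R$, then*
$$E_+(\mathbf R)\le\lambda\bigl(E_0(\rho)-\rho I(\rho)\bigr)+(1-\lambda)\mu(1/3).$$

*Proof.* Write $I=I(\rho)$ and $t=\lfloor\lambda n\rfloor$. Choose $\eta>0$ with $\lambda(I+\eta)<R$. Call $m$ *typical* for $y^t$ if
$$\Bigl|\sum_{u\le t}\imath(b_u(m),y_u)-tI\Bigr|\le\eta t,$$
and let $\kappa(y^t)$ be the number of typical messages.

When $m$ is sent over the channel $V$, the summands are independent and identically distributed, whatever the feedback code. So for large $n$, each $m$ is typical with probability at least $1/2$. Summing over $m$ gives
$$\sum_{y^t}q^{\otimes t}(y^t)\,\kappa(y^t)\ge\tfrac12Ne^{-t(I+\eta)}.\tag{15}$$

By (14), each typical message has likelihood at least $q^{\otimes t}(y^t)e^{st(I-\eta)-tE_0(\rho)}$ under $W$. Form at least $(\kappa(y^t)-2)/3$ disjoint triples of typical messages. Apply Lemma 5 with $a=1/3$ to the log-likelihood increments of each triple over the last $n-t$ slots. Together with (1) and (15), this gives
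$$NP_e\ge\frac13\Bigl(\tfrac12Ne^{-t(I+\eta)}-2\Bigr)\exp\bigl(st(I-\eta)-tE_0(\rho)-(n-t)\mu(1/3)-\Lambda(\sqrt n+2)\bigr).$$
The quantity $Ne^{-t(I+\eta)}$ tends to infinity. Take logarithms, divide by $n$, and let $n\to\infty$ and then $\eta\to0$. ∎

Put $\bar\rho=\rho_{1/3}$. There are three cases.

- If $R>C$, Lemma 6 with $\rho=0$ and $\lambda=1$ gives $E_+(\mathbf R)\le0\le F_{1/3}(R)$.
- If $I(\bar\rho)<R\le C$, continuity gives $\rho\in[0,\bar\rho]$ with $R-I(\rho)$ positive and arbitrarily small. Lemma 6 with $\lambda=1$ gives $E_+(\mathbf R)\le F_{1/3}(R)+\bar\rho\,(R-I(\rho))$.
- If $R\le I(\bar\rho)$, take $\rho=\bar\rho$ and let $\lambda$ increase to $R/I(\bar\rho)$. Since $E_0(\bar\rho)=\mu(1/3)$, Lemma 6 gives $E_+(\mathbf R)\le E_0(\bar\rho)-\bar\rho R\le F_{1/3}(R)$.

In every case $E_+(\mathbf R)\le F_{1/3}(R)$. ∎

## Appendix C: Proof of Theorem 4

A multiple-access code is also a single-user code for the message vector, so the converse is Berlekamp's bound.

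For achievability, let $-\ell_t(m)$ be the number of slots $u\le t$ with $y_u\ne b_u(m)$. Fix $0<z\le\sqrt5-2$. Run RPS on these scores with $a=1/3$ and $s=-1/\ln z$, and with $k$ and $L$ as in Theorem 1. Lemmas 1–3 hold for every $s>0$. We use them with $\{w_0,w_1\}=\{1,e^{-1}\}$ and $\Lambda=1$.

Whatever the output, $\psi$ increases by at most $s\ln\frac{1+z}2+\varepsilon$ under Rule 2, and by at most $-\frac13+\varepsilon$ under the other rules. The first bound is at least as large as the second. Indeed, $u=z^{1/3}$ satisfies $u\le(\sqrt5-1)/2$, so
$$1+z-2z^{1/3}=(u-1)(u^2+u-1)\ge0.$$
It follows that
$$\psi(\ell_n)\le s\ln N+ns\ln\frac{1+z}2+O(n^{2/3}).$$

Suppose that two message vectors each disagree with the output in at most $\tau n$ slots. For every $i$, the point mass on one of them is feasible in (4). Hence $\psi(\ell_n)\ge-\tau n-2^KL$. For large $n$, the two bounds are incompatible when
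$$R<\ln\frac2{1+z}+\tau\ln z.$$
At such rates, the true message vector is the only one with at most $\tau n$ disagreements. The choice $z=\min\{\tau/(1-\tau),\sqrt5-2\}$ makes the right side equal to $C_{\rm B}(\tau)$. ∎
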